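# Integrals of Ricci Curvature, Simplicial Volume and Cartesian Powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the spherical volume of a closed $n$-manifold by the $L^{n/2}$-norm of the negative part of its Ricci curvature, with the sharp constant, and we show that the best constant in Gromov's inequality for simplicial volume is $n^ne^{O(n)}$. We also prove that simplicial volumes of Cartesian powers, unless they vanish, grow superexponentially.

## 1. Spherical and simplicial volumes

Let $X=(X,g)$ be a closed connected oriented Riemannian $n$-manifold, with universal covering $\tilde X$ and fundamental group $\Gamma$. The *simplicial volume* $\|X\|$ is the infimum of the $\ell^1$-norms of its real fundamental cycles. The *spherical volume* is
$$
\operatorname{SphVol}(X)=\inf_\Phi\int_X \operatorname{Jac}\Phi ,
$$
where $\Phi$ runs over the $\Gamma$-equivariant $C^1$-maps from $\tilde X$ to the unit sphere in $\ell^2(\Gamma)$.[^1] Neither number depends on $g$.

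Let $\rho(x)\ge0$ be the least non-negative number such that $\operatorname{Ric}_x\ge-\rho(x)g$.

**1.A. The hyperbolic case.** We use the following theorem of Besson, Courtois and Gallot [3].

*For $n\ge3$ the barycentre map* $\operatorname{bar}$, *from the positive functions in the unit sphere of $L^2(\partial\mathbb H^n)$ to $\mathbb H^n$, is $C^1$ and equivariant. It multiplies $n$-volumes by at most*
$$
b_n=\bigl(4n/(n-1)^2\bigr)^{n/2}.
$$

Let $P_y$, $y\in\mathbb H^n$, be the Poisson kernels, normalized to have integral one. For any points $y_i$, the map of unit spheres
$$
(s_i)\mapsto\Bigl(\sum_i s_i^2P_{y_i}\Bigr)^{1/2}\tag{1.1}
$$
is 1-Lipschitz by the Cauchy–Schwarz inequality. Take an orbit for the $y_i$ and compose $\Phi$ with (1.1) and with $\operatorname{bar}$. This shows that if $X$ maps with degree $d$ to a closed hyperbolic $n$-manifold $Y$, then
$$
\operatorname{SphVol}(X)\ge |d|\,b_n^{-1}\operatorname{vol}(Y).\tag{1.2}
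$$

Also $\|Y\|=\operatorname{vol}(Y)/v_n$, where $v_n\sim e\sqrt n/n!$ is the volume of the regular ideal simplex [9, 10].

**1.B. The problem of the constant.** Let $c_n$ be the least number such that
$$
\operatorname{Ric}\ge-(n-1)\quad\Longrightarrow\quad \|X\|\le c_n\operatorname{vol}(X).
$$
Gromov [9] proved that $c_n\le n!\,(n-1)^n$ and raised the question of the best constant, the natural candidate being $1/v_n$. The best earlier bound known to me is $c_n\le n!\,(n-1)^nn^{-n/2}$, from [2]. This leaves $c_n^{1/n}$ anywhere between the orders $n$ and $n^{3/2}$.

These proofs rely on volume comparison. That comparison extends to $L^p$-bounds on $\rho$ for $p>n/2$ [8], but not to the scale invariant exponent $p=n/2$. At this exponent, an inequality with some dimensional constant follows from the integral scalar curvature theorem of [13], which we do not use.

**1.C. Theorem.** *If $n\geq3$, then*
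$$
\operatorname{SphVol}(X)\le\Bigl(\frac{n-1}{4n}\Bigr)^{n/2}\int_X\rho^{n/2}.
$$

By (1.2), equality holds for hyperbolic manifolds, so the constant is sharp.

**1.D. $\sqrt{n!}$-Theorem.** *For all $n$,*
$$
\|X\|\le 2^n\sqrt{n!}\,\operatorname{SphVol}(X).
$$

The corresponding inequality in [2] has $n!$ in place of $\sqrt{n!}$. The two theorems are proved in Sections 2 and 3.

### Corollaries

**1.E₁.** If $n\geq 3$, then every metric on $X$ satisfies
$$
\|X\|\le\sqrt{n!}\,\Bigl(1-\frac1n\Bigr)^{n/2}\int_X\rho^{n/2}.\tag{1.3}
$$

**1.E₂. The order of $c_n$.** Consequently,
$$
\frac1{v_n}\le c_n\le\frac{\sqrt{n!}\,(n-1)^n}{n^{n/2}},
$$
and Stirling's formula gives
$$
\frac ne\,(1-o(1))\le c_n^{1/n}\le\frac n{\sqrt e}\,(1+o(1)).
$$
The same bounds hold for the best constant in $\|X\|\le \mathrm{const}\int_X(\rho/(n-1))^{n/2}$.

This settles the order of growth in 1.B. It does not give the exact value of $c_n$: the ratio of our two bounds is asymptotic to $(n/2\pi)^{1/4}e^{n/2}$.

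**1.E₃. Entropy.** The volume entropy $h$ of $g$ satisfies $\operatorname{SphVol}(X)\le(h^2/4n)^{n/2}\operatorname{vol}(X)$, see [2]. Hence
$$
\|X\|\le\sqrt{n!/n^n}\;h^n\operatorname{vol}(X).
$$
This coefficient decays exponentially, whereas the coefficient $n!/n^{n/2}$ of [2] grows superexponentially.

## 2. Almost harmonic partitions of unity

For a function $u$ on $\tilde X$, write $u_\gamma(x)=u(\gamma^{-1}x)$. Fix a smooth compactly supported $\chi\ge0$ with $\sum_\gamma\chi_\gamma=1$. For $0<\varepsilon\le1$, let
$$
u=\varepsilon\int_0^\infty e^{-\varepsilon t}e^{t\Delta}\chi\,dt,\qquad \Delta=\operatorname{div}\nabla .
$$
The function $u$ is smooth and positive. The heat kernel of $X$ is the sum of the translates of the heat kernel of $\tilde X$, so
$$
\Delta u=\varepsilon(u-\chi),\qquad \sum_\gamma u_\gamma=1 .
$$
In particular $\int_{\tilde X}uf=\int_Xf$ for continuous $\Gamma$-invariant $f$. Put
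$$
a=\nabla\log u,\qquad w=|a|^2,\qquad A=\nabla^2\log u,\qquad s=\frac{\Delta u}{u}=\varepsilon-\frac{\varepsilon\chi}u .
$$
In this section, constants $C$ may depend on $(X,g,\chi)$ but not on $\varepsilon$.

**2.A. Lemma.** *We have $|\nabla^ju|\le Cu$ for $j\le3$, and*
$$
\int_{\tilde X}u\,(|s|+|\nabla s|)\le C\varepsilon .
$$

*Proof.* Since $\varepsilon\le1$, we have $u\ge\varepsilon\int_0^\infty e^{-t}e^{t\Delta}\chi\,dt$. Hence $u\ge\varepsilon/C$ on the 2-neighbourhood of the support of $\chi$, and $|s|\le C$ everywhere.

The manifold $\tilde X$ is cocompact. Harnack's inequality for $\Delta u=su$ therefore shows that the values of $u$ on any unit ball are comparable, with a constant independent of the ball and of $\varepsilon$. The interior Schauder estimate for $\Delta u-\varepsilon u=-\varepsilon\chi$ now gives
$$
|\nabla^ju|(x)\le C\Bigl(\sup_{B(x,1)}u+\varepsilon\|\chi\|_{C^2(B(x,1))}\Bigr)\le Cu(x),\qquad j\le 3.
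$$
Finally, $u|s|\le\varepsilon(u+\chi)$ and $u|\nabla s|=\varepsilon|\nabla\chi-\chi a|$. Integrating these gives the second claim. ∎

**2.B. $L^p$-Proposition.** *For all $n\ge2$ and $p\ge3/2$,*
$$
\limsup_{\varepsilon\to0}\int_{\tilde X}u\,w^p\le(n-1)^p\int_X\rho^p .
$$

The range of $p$ does not depend on the dimension.[^2]

*Proof.* Let $\beta=p-2\ge-1/2$, fix $\delta>0$ and put $W=w+\delta$. Write $\approx$ and $\lesssim$ for equalities and inequalities up to an error of at most $C_{\delta,p}\,\varepsilon$. Integrals are over $\tilde X$ unless indicated otherwise.

By 2.A, the vector fields to which we apply the divergence theorem are bounded by multiples of the integrable function $u$, and so are their divergences. Hence there are no boundary terms at infinity [7].

Since $\operatorname{div}(ua)=us$,
$$
\int uW^\beta\langle a,\nabla w\rangle=-\frac1{\beta+1}\int us\,W^{\beta+1}\approx0 .\tag{2.1}
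$$
Since $\operatorname{tr}A=s-w$, Bochner's formula reads
$$
\tfrac12\Delta w=|A|^2+\langle a,\nabla s\rangle-\langle a,\nabla w\rangle+\operatorname{Ric}(a,a).
$$
Multiply it by $uW^\beta$ and integrate. The left-hand side becomes
$$
-\frac12\int uW^\beta\langle a,\nabla w\rangle-\frac\beta2\int uW^{\beta-1}|\nabla w|^2 .
$$
By (2.1) and 2.A, we obtain
$$
\int uW^\beta\Bigl(|A|^2+\frac\beta2\frac{|\nabla w|^2}{W}\Bigr)\approx-\int uW^\beta\operatorname{Ric}(a,a)\le\int uW^\beta w\rho .\tag{2.2}
$$

At a point where $a\ne0$, choose an orthonormal frame with $e_1=a/|a|$. Then
$$
|\nabla w|^2=4w\sum_jA_{1j}^2,\qquad \langle a,\nabla w\rangle=2wA_{11}.
$$
Since $\beta\ge-1/2$ and $w\le W$, it follows that
$$
\begin{aligned}
|A|^2+\frac\beta2\frac{|\nabla w|^2}{W}&\ge|A|^2-\sum_jA_{1j}^2\ \ge\sum_{i,j\ge2}A_{ij}^2\\
&\ge\frac{(w+A_{11}-s)^2}{n-1}\ \ge\ \frac{w^2+\langle a,\nabla w\rangle-2ws}{n-1}.
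\end{aligned}
$$
Where $a=0$, the inequality between the first and the last expression is trivial. Insert it in (2.2) and use (2.1) and 2.A once more:
$$
\int uW^\beta w^2\lesssim(n-1)\int uW^\beta w\rho .
$$

The values of $w$ lie in an interval $[0,C]$ independent of $\varepsilon$. On this interval $W^\beta w^2\to w^p$ and $W^\beta w\to w^{p-1}$ uniformly as $\delta\to0$. Moreover $\int u=\operatorname{vol}(X)$. Choosing first $\delta$ and then $\varepsilon$ small, we see that
$$
\int uw^p\le(n-1)\int uw^{p-1}\rho+o(1)\qquad(\varepsilon\to0).
$$
By Hölder's inequality, the integral on the right is at most $(\int uw^p)^{1-1/p}(\int_X\rho^p)^{1/p}$. Thus the finite number $I=\limsup\int uw^p$ satisfies
$$
I\le(n-1)\,I^{1-1/p}\Bigl(\int_X\rho^p\Bigr)^{1/p},
$$
which is the assertion. ∎

**2.C. Proof of Theorem 1.C.** The map $\Phi=(\sqrt{u_\gamma})_{\gamma\in\Gamma}$ is equivariant and takes values in the unit sphere. It is $C^1$, because $|\nabla\sqrt u|\le C\sqrt u$ and $\sum u_\gamma$ converges locally uniformly by Dini's theorem.

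We have $|d\Phi|^2=\frac14\sum_\gamma u_\gamma w_\gamma$. The arithmetic–geometric mean inequality and Jensen's inequality give
$$
\operatorname{Jac}\Phi\le\Bigl(\frac{|d\Phi|^2}n\Bigr)^{n/2}\le(4n)^{-n/2}\sum_\gamma u_\gamma w_\gamma^{n/2}.
$$
Therefore
$$
\operatorname{SphVol}(X)\le(4n)^{-n/2}\int_{\tilde X}u\,w^{n/2},
$$
and 2.B applies with $p=n/2\geq 3/2$. ∎

**2.D. Spectral corollary.** The bottom of the spectrum of $-\Delta$ on $\tilde X$ satisfies
$$
\lambda_0(\tilde X)\le\frac{n-1}4\Bigl(\frac1{\operatorname{vol}(X)}\int_X\rho^{3/2}\Bigr)^{2/3},
$$
with equality for hyperbolic $X$.

In fact, the Rayleigh quotient of $\sqrt u$ is $\int uw/4\operatorname{vol}(X)$, and we apply Hölder's inequality and 2.B with $p=3/2$. With a pointwise bound on $\rho$, this is Cheng's inequality [4].

## 3. The $\sqrt{n!}$-inequality

By a *cocycle* we mean a real $\Gamma$-invariant function $c(\gamma_0,\dots,\gamma_n)$ with zero coboundary. We denote by $\langle c,X\rangle$ the value of its cohomology class on the image of $[X]$ in $H_n(\Gamma;\mathbb R)$.

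**3.A. Two standard facts.**

(i) *Duality* [9]. The simplicial volume $\|X\|$ is the supremum of $|\langle c,X\rangle|$ over the cocycles with $\sup|c|\le1$. The supremum is unchanged if $c$ is required to be alternating.

(ii) *The Čech–de Rham formula* (compare [6]). Let $t$ be a smooth compactly supported function on $\tilde X$ with $\sum t_\gamma=1$, and let $c$ be an alternating cocycle. Then the $\Gamma$-invariant form
$$
\omega=\sum_{\gamma_0,\dots,\gamma_n}c(\gamma_0,\dots,\gamma_n)\,t_{\gamma_0}\,dt_{\gamma_1}\wedge\dots\wedge dt_{\gamma_n}
$$
satisfies $|\int_X\omega|=|\langle c,X\rangle|$.

To check the normalization, let the $t_i$ be the barycentric coordinates on an $n$-simplex. The sum is then $n!\,c(0,\dots,n)\,dt_1\wedge\dots\wedge dt_n$, and its integral is $c(0,\dots,n)$.

**3.B. Proof of Theorem 1.D.** An equivariant map has the form $\Phi=(\varphi_\gamma)$ for a single function $\varphi$.

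We may assume that $\varphi$ is smooth and compactly supported. Indeed, over a compact set the values of $\Phi$, and those of $d\Phi$ on unit vectors, form compact subsets of $\ell^2(\Gamma)$. They therefore have uniformly small tails. Multiply $\varphi$ by a 1-Lipschitz smooth cutoff which equals one on a large ball, smooth the result, and normalize. This changes $\Phi$ arbitrarily little in the $C^1$-topology.

Take an alternating cocycle with $|c|\le1$ and apply (ii) to $t=\varphi^2$. For an orthonormal frame $e_1,\dots,e_n$ at a point, put
$$
D(\gamma_1,\dots,\gamma_n)=\det\bigl(d\varphi_{\gamma_i}(e_j)\bigr).
$$
By the Cauchy–Binet formula, the sum of $D^2$ over all *ordered* $n$-tuples is $n!\,(\operatorname{Jac}\Phi)^2$. Sum first over $\gamma_0$, using $\sum\varphi_\gamma^2=1$, and then apply the Cauchy–Schwarz inequality:
$$
\begin{aligned}
|\omega(e_1,\dots,e_n)|&\le2^n\sum_{\gamma_1,\dots,\gamma_n}|\varphi_{\gamma_1}\cdots\varphi_{\gamma_n}|\,|D(\gamma_1,\dots,\gamma_n)|\\
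&\le2^n\Bigl(\sum D^2\Bigr)^{1/2}=2^n\sqrt{n!}\,\operatorname{Jac}\Phi .
\end{aligned}
$$
Integration over $X$ and (i) finish the proof. ∎

## 4. Cartesian powers

The product inequalities of [9] say that
$$
\|X\|^k\le\|X^k\|\le\frac{(nk)!}{(n!)^k}\,\|X\|^k .
$$
Up to exponential factors, they allow any growth between $1$ and $k^{nk}$. Neither extreme occurs.

**4.A. Theorem.** *Let $n\geq 2$.*

(a) *There is a constant $\kappa_n>0$ such that all closed connected oriented $n$-manifolds $X_1,\dots,X_k$ satisfy*
$$
\|X_1\times\dots\times X_k\|\ge\kappa_n^k\,k^{\lceil n/2\rceil k/2}\prod_i\|X_i\| .
$$

(b) *For every $X$ there is a constant $C$ such that $\|X^k\|\le C^kk^{nk/2}$ for all $k$.*

(c) *If $X$ is hyperbolic and $n\ge3$, then $\|X^k\|=k^{nk/2}e^{O(k)}$.*

In particular, $\|X\|>0$ implies $\|X^k\|^{1/k}\to\infty$.

The proof of (a) uses the following bound. It is a form of the Yang–Bell inequality for fermionic density matrices [14, 1], and we include a proof.

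**4.B. Lemma.** *For $\alpha\in\Lambda^n\mathbb R^N$, the operator $E_\alpha=\alpha\wedge\cdot$ on $\Lambda^*\mathbb R^N$ satisfies*
$$
\|E_\alpha\|^2\le C_nN^{\lfloor n/2\rfloor}|\alpha|^2,
$$
*where $C_n$ depends only on $n$.*

*Proof.* We use induction on $n$, the case $n=0$ being trivial. For $J\subset\{1,\dots,N\}$, let $\alpha_J$ be the contraction of $\alpha$ with the basis vectors $e_j$, $j\in J$, in increasing order. Then
$$
\sum_{|J|=j}|\alpha_J|^2=\binom nj|\alpha|^2 .\tag{4.1}
$$

Let $n>0$ be even. Since $\alpha=\frac1n\sum_je_j\wedge\alpha_{\{j\}}$ and $\|E_{e_j}\|\le1$,
$$
\|E_\alpha\|^2\le\frac N{n^2}\sum_j\|E_{\alpha_{\{j\}}}\|^2\le\frac{C_{n-1}}nN^{n/2}|\alpha|^2 .
$$

For odd $n$ we use the following identity, valid for any two $n$-forms:
$$
E_{\alpha'}^*E_\alpha=\sum_{|J|\le n}(-1)^{n-|J|}E_{\alpha_J}E_{\alpha'_J}^* .\tag{4.2}
$$
By bilinearity, it suffices to check it for $\alpha=e_S\wedge e_P$ and $\alpha'=e_S\wedge e_Q$, where $S,P,Q$ are disjoint and $|P|=|Q|$. Put $\pi_j=E_{e_j}E_{e_j}^*$. The anticommutation relations turn the left-hand side into
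$$
(-1)^{|P|}E_{e_P}E_{e_Q}^*\prod_{j\in S}(1-\pi_j).
$$
On the right only the sets $J\subset S$ contribute, and for these
$$
E_{\alpha_J}E_{\alpha'_J}^*=E_{e_P}E_{e_Q}^*\prod_{j\in S\setminus J}\pi_j .
$$
Expanding the first product proves (4.2).

Now let $n$ be odd and $\alpha'=\alpha$. The term $J=\emptyset$ in (4.2) is $-E_\alpha E_\alpha^*\le0$. Hence
$$
\|E_\alpha\|^2\le\sum_{J\ne\emptyset}\|E_{\alpha_J}\|^2 .
$$
The forms on the right have degree at most $n-1$. The induction hypothesis and (4.1) bound the sum by $C_nN^{(n-1)/2}|\alpha|^2$. ∎

*Proof of 4.A.* Let $N=nk$.

(a) Choose $n$-cocycles $c_i$ on $\pi_1(X_i)$ with $|c_i|\le1$, and pull them back to $G=\prod_i\pi_1(X_i)$. To a tuple $(\gamma_0,\dots,\gamma_m)$ in $G$, assign the following constant forms on the standard $m$-simplex:
$$
\alpha_i=n!\sum_{1\le j_1<\dots<j_n\le m}c_i(\gamma_0,\gamma_{j_1},\dots,\gamma_{j_n})\,dt_{j_1}\wedge\dots\wedge dt_{j_n}.
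$$
The integrals of $\alpha_i$ over the $n$-faces containing the vertex $0$ are the values of $c_i$. By Stokes' formula and the cocycle identity, the same holds for all $n$-faces. This property characterizes $\alpha_i$ among constant forms, so these forms are compatible with restriction to faces.

By the simplicial de Rham theorem [6], integration of compatible forms induces a ring isomorphism onto $H^*(G;\mathbb R)$. Therefore
$$
c(\gamma_0,\dots,\gamma_N)=\int_{\Delta^N}\alpha_1\wedge\dots\wedge\alpha_k
$$
is a cocycle which represents $[c_1]\smile\dots\smile[c_k]$.

Use the Euclidean structure in which $dt_1,\dots,dt_N$ are orthonormal. Then
$$
|\alpha_i|^2\le(n!)^2\binom Nn\le n!\,N^n,\qquad \operatorname{vol}(\Delta^N)=\frac1{N!}\le\Bigl(\frac eN\Bigr)^N .
$$
Applying 4.B $k$ times, we get
$$
|c|\le\bigl(C_n\,n!\,N^{n+\lfloor n/2\rfloor}\bigr)^{k/2}\Bigl(\frac eN\Bigr)^{nk}=\bigl(C_n\,n!\,e^{2n}\bigr)^{k/2}N^{-\lceil n/2\rceil k/2}.
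$$
Since $|\langle c,X_1\times\dots\times X_k\rangle|=\prod_i|\langle c_i,X_i\rangle|$, the claim follows from 3.A(i).

(b) Scale $g$ so that $\operatorname{Ric}\ge-1$. The product metric satisfies the same bound, so for $k\geq2$ inequality (1.3) gives
$$
\|X^k\|\le\sqrt{N!}\,\operatorname{vol}(X)^k .
$$

(c) We use barycentric simplices, as in [11], and take barycentres factor by factor, as in [5]. Fix $o\in\mathbb H^n$. Identify $\Delta^N$ with the positive part of the unit sphere $S^N$ by radial projection.

Given $\gamma_i=(\gamma_i^1,\dots,\gamma_i^k)\in\Gamma^k$ for $0\le i\le N$, define $f_j\colon\Delta^N\to\mathbb H^n$ by
$$
f_j(s)=\operatorname{bar}\Bigl(\bigl(\textstyle\sum_is_i^2P_{\gamma_i^jo}\bigr)^{1/2}\Bigr).
$$
The simplices $(f_1,\dots,f_k)$ are equivariant and compatible with faces. Integrating the volume form of $(\mathbb H^n)^k$ over them gives a cocycle $c$ with $|\langle c,X^k\rangle|=\operatorname{vol}(X)^k$.

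The pullback of the volume form of $\mathbb H^n$ by $f_j$ is a *decomposable* $n$-form on $S^N$. By 1.A, its norm is at most $b_n$. By Hadamard's inequality, the product of these $k$ forms has norm at most $b_n^k$. Hence
$$
|c|\le b_n^k\operatorname{vol}(S^N)\le b_n^k\,(C/N)^{N/2}
$$
for an absolute constant $C$. Together with 3.A(i) and (b), this proves (c). ∎

**4.C. Questions.** (i) Does (c) hold for every $X$ with $\|X\|>0$?

(ii) Does 1.C remain true if $\rho$ is replaced by $\frac1n$ times the negative part of the scalar curvature? By 1.D, this would give the inequality of [13] with a constant of the optimal order.

[^1]: This invariant was introduced in [2], with $L^2(\tilde X)$ in place of $\ell^2(\Gamma)$. The latter space embeds in the former equivariantly and isometrically.

[^2]: The pointwise computation in the proof is the one behind Yau's gradient estimate [15]. Integral identities for positive harmonic functions on coverings of closed manifolds go back to Kaimanovich and Ledrappier, see [12] and the references therein. Here integration against $uw^{p-2}$ replaces the maximum principle.
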